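\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\tAf}{\widetilde{\mathcal{A}}_{\mathrm{fin}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Fuk}{\mathrm{Fuk}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
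\DeclareMathOperator{\fib}{fib}

\begin{document}

\title{Fukaya categories of higher-genus surfaces and geodesic laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ind-completed Fukaya category of a closed surface $\Sigma$ of genus $g\geq 2$, over any commutative ring, is the category of global sections of an explicit sheaf of categories on $\Sigma$ itself. It can therefore be glued from any open cover, and in particular from discs. We construct one sheaf for each geodesic lamination, and determine exactly which of these sheaves compute the Fukaya category; all measured laminations qualify. When the lamination is a pants decomposition we recover the local-to-global principle of Pascaleff and Sibilla.
\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

The Fukaya category of an open surface is a local object. Kontsevich \cite{Ko} proposed that it should be assembled from categories of type $A$ placed along a skeleton, and this was carried out by Dyckerhoff--Kapranov \cite{DK} and Haiden--Katzarkov--Kontsevich \cite{HKK}. A closed surface has no skeleton, and Seidel \cite{Se3} suggested pants decompositions as a substitute. Gluing along pants was established for open surfaces by Lee \cite{Le} and Pascaleff--Sibilla \cite{PS1}; see also \cite{Pa}. Auroux--Smith \cite{AS} showed how to cut a closed surface along one curve. Pascaleff and Sibilla \cite{PS2} then proved that, in characteristic zero, the Fukaya category of a closed surface of genus $g\ge2$ is the limit of the wrapped categories of the pants and cylinders of a pants decomposition.

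That theorem concerns one special kind of cover, whose members are not simply connected. It cannot be refined by taking wrapped categories of small open sets, because the wrapped category of a disc is zero. The descent theorem of Abouzaid--Groman--Varolgunes \cite{AGV}, which holds in all dimensions, also restricts the cover: it must be weakly involutive, and the local categories are defined by Floer theory in the ambient manifold. In another direction, Tamarkin \cite{Ta} and Tsygan \cite{Ts} have proposed local constructions of categories which are expected to model the Fukaya category of a closed manifold.

In this paper we remove the restriction on the cover for closed surfaces of genus $g\geq2$. The role of the skeleton is taken over by a geodesic lamination, of which a pants decomposition is a very special example.

\subsection{Main results}
Let $\Sigma=\bH/\Gamma$ be a closed oriented hyperbolic surface and $R$ a nonzero commutative ring. We write $\Fuk(\Sigma)$ for the split-closed $\Z/2$-graded balanced Fukaya category over $R$, and $\Fuk_\infty(\Sigma)$ for its Ind-completion. For the version over the Novikov field see Remark \ref{novikov}.

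To a geodesic lamination $\lambda\subset\Sigma$ we attach a sheaf $\cF_\lambda$ of presentable dg categories on $\Sigma$, for the ordinary topology. Its sections over a small disc are modules over a category of type $A$, which is built from the cyclic order of the ends of the leaves and complementary regions meeting the disc. No holomorphic curves or areas enter the definition. A leaf can spiral onto a closed leaf in two senses, which we call positive and negative (Section \ref{geometry}).

\begin{theorem}\label{main}
Let $\lambda$ be any geodesic lamination of $\Sigma$.
\begin{enumerate}
\item There is a fully faithful functor
\[
\Fuk_\infty(\Sigma)\longrightarrow\cF_\lambda(\Sigma).
\]
It is an equivalence if and only if no leaf of $\lambda$ spirals negatively. In particular it is an equivalence for every measured lamination.
\item If $\lambda\neq\varnothing$ and $N$ is a component of $\Sigma\setminus\lambda$, then $\cF_\lambda$ is locally constant on $N$, and $\cF_\lambda(N)$ is the Ind-completion of the topological Fukaya category $\cW(N)$.
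\end{enumerate}
\end{theorem}

Here $\cW(N)$ is the combinatorial model of the (partially) wrapped category of $N$ from \cite{DK,HKK}. If $\lambda$ is maximal, then $\Sigma\setminus\lambda$ consists of $4g-4$ ideal triangles, and on each of them $\cF_\lambda$ is the constant sheaf of representations of the $A_2$ quiver. When the functor in (1) is not an equivalence we still describe its image (Proposition \ref{global}).

For a suitable lamination all the local categories are elementary. Let $\Mod_R$ be the derived category of $\Z/2$-graded complexes, and $\sA_n$ the path category of the linear quiver with $n$ vertices.

\begin{corollary}\label{discs}
There is a sheaf of categories $\cF$ on $\Sigma$ such that, for every open cover $\{U_i\}$,
\[
\Fuk_\infty(\Sigma)\simeq\varprojlim\Big(\prod_i\cF(U_i)\rightrightarrows\prod_{i,j}\cF(U_i\cap U_j)\ \cdots\Big),
\]
and such that on every sufficiently small round disc about a given point, $\cF$ takes one of the three values
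\[
\Mod(\sA_2),\qquad\Mod(\sA_3),\qquad\Fun(\bN,\Mod_R)\times_{\Mod_R}\Fun(\bN,\Mod_R).
\]
The last is the category of pairs of direct sequences with an identification of their colimits.
\end{corollary}

When all leaves are closed, the gluing formula also holds before Ind-completion.

\begin{theorem}\label{multicurve}
Let $\lambda$ be a nonempty union of disjoint simple closed geodesics. Then
\[
\Fuk(\Sigma)\simeq\varprojlim\Big(\prod_{N\in\pi_0(\Sigma\setminus\lambda)}\cW(N)\rightrightarrows\prod_{c\in\pi_0(\lambda)}\Perf R[t^{\pm1}]\Big),
\]
where the two arrows restrict to the cylinder around $c$ from its two sides.
\end{theorem}

For a pants decomposition and a field of characteristic zero this is the local-to-global principle of \cite[Theorem 1.1]{PS2}. Our proof does not use that result. All of these statements rest on a description of the Fukaya category that does not involve $\lambda$. Let $S=\partial\bH$, and let $\cP(S)$ be the category of continuous modules over the chords of $S$, defined in Section \ref{chords}.

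\begin{theorem}\label{circle}
There is an equivalence $\Fuk_\infty(\Sigma)\simeq\cP(S)^\Gamma$.
\end{theorem}

The idea is that a brane is determined by the Floer complexes of its preimage with all the geodesics of $\bH$. These complexes satisfy exact triangles, and vary continuously from one side. A lamination cuts $\bH$ in a tree-like way, and the category of chords glues along any such cutting.

Several ingredients come from earlier work. The use of an infinite cover and of equivariant objects is the strategy of \cite{PS2}; here the cover is the universal one. The category of chords of a finite set, with its gluing property, is due to Dyckerhoff--Kapranov \cite{DK}. Its version for the whole circle, and the link with laminations, are due to Igusa--Todorov \cite{IT1,IT2}. One-sided continuity is a familiar condition for persistence modules. Split-generation by simple closed curves, which we obtain over $\Z$ along the way, is known in characteristic zero \cite{Se2,Ef,AS}.

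\begin{remark}
We do not treat genus zero or one. Also, the Ind-completion in Theorem \ref{main} cannot be dropped: $\Fuk(\Sigma)$ is the category of compact objects of $\cF_\lambda(\Sigma)$, but the restriction of a compact object to a small disc need not be compact.
\end{remark}

\section{Preliminaries}

\subsection{Notations and conventions}
A dg category is $R$-linear and $\Z/2$-graded, or equivalently $R[u^{\pm1}]$-linear with $\deg u=2$. Small dg categories are considered up to Morita equivalence, and all limits and colimits are homotopical. We write $\Mod\cC$ for the derived $\infty$-category of right modules, $h_x$ for a representable module, and $\Perf\cC$ for the compact modules. The functor $\Mod$ turns colimits into limits along restriction functors. A superscript $\Gamma$ on a category denotes homotopy fixed points.

Since $\sA_n$ is free on its quiver, a functor out of it is determined up to isomorphism by $n$ objects and $n-1$ homotopy classes of morphisms.

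\subsection{Preliminaries on hyperbolic surfaces}\label{geometry}
We orient $S$ clockwise and identify it with $\R/\Z$. Inequalities between points of $S$ refer to suitable lifts to $\R$. For $x<y<x+1$ we write $(x,y)$ for the open arc, and $[x,y]$ for the \emph{chord}, that is, the oriented geodesic from $x$ to $y$. We put
\[
[x,y]\prec[x',y']\quad\text{if}\quad x<x'<y<y'<x+1 .
\]
An \emph{axis} is an oriented lift of a primitive closed geodesic, and $D\subset S$ is the countable set of endpoints of axes. Axes are dense among all chords. Two axes with a common endpoint agree up to orientation. Every nonempty $\Gamma$-invariant subset of $S$ is dense.

Let $\lambda$ be a geodesic lamination, with preimage $\tilde\lambda\subset\bH$. A \emph{gap} is a component of $\bH\setminus\tilde\lambda$, and a \emph{stratum} is a gap or a leaf of $\tilde\lambda$. A stratum $\sigma$ has a closed ideal boundary $\partial\sigma\subset S$. A gap is the interior of the convex hull of its ideal boundary, and its boundary leaves correspond to the components of $S\setminus\partial\sigma$. A \emph{spike} is a gap together with a common endpoint of two of its boundary leaves. We use the following standard facts \cite[Chapters 3--4]{CB}. The lamination has empty interior. If it is nonempty, each complementary region completes to a finite-area surface with geodesic boundary. There are finitely many gaps and finitely many spikes modulo $\Gamma$.

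Suppose that $[y,y']$ lifts a closed leaf and that $[y,z]$ is another leaf of $\tilde\lambda$. The image of $[y,z]$ then spirals onto the closed leaf. We say that it does so \emph{negatively} if $y<z<y'<y+1$, and \emph{positively} otherwise. The support of a transverse measure has no spiralling leaves.

\subsection{Preliminaries on the Fukaya category}\label{fukaya}
We use the balanced Fukaya category of \cite[Section 6]{Se2}, \cite[Section 6.1]{PS2}. As symplectic form we take the hyperbolic area form, and as balancing form the Levi-Civita connection form. Closed geodesics are then balanced, and every balanced simple closed curve is Hamiltonian isotopic to one.

Let $\cA$ be the $A_\infty$-category over $\Z$ whose objects are the oriented primitive closed geodesics with a spin structure. We allow immersed geodesics, as in \cite{Ab,AS}; they are unobstructed because their lifts are embedded. Each morphism complex has finitely many generators, and operations count rigid solutions of the perturbed Cauchy--Riemann equation, without weights. Balancing bounds the energy, so that \emph{for fixed boundary curves there are finitely many rigid solutions}. We set
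\[
\Fuk(\Sigma)=\Perf(\cA\otimes R),\qquad\Fuk_\infty(\Sigma)=\Mod(\cA\otimes R).
\]
We will see in Proposition \ref{generation} that the simple geodesics already split-generate. So this is the category of \cite{Se2,PS2}.

\begin{remark}\label{novikov}
Balanced curves also split-generate the area-weighted category over the complex Novikov field $\Lambda$ \cite[Proposition 2.15]{AS}. On such curves a rescaling of the generators turns the area weight in $\mu^d$ into $\nu^{d-2}$, for a fixed $\nu\in\Lambda^\times$. This amounts to rescaling $u$; see \cite[Section 3.2]{PS2}. Our theorems therefore hold for that category too, with $R=\Lambda$ and with the periodicity of the combinatorial categories rescaled accordingly.
\end{remark}

\section{Chords and categories}\label{chords}

\subsection{The local model}
Consider the linear category whose objects are the points of $S$, and whose morphisms are freely spanned by the homotopy classes of positive paths, constant paths included. The full loop is a central element $w$. We regard the chord $[x,y]$ as the matrix factorization $x\rightleftarrows y$ of $w$ given by the two shortest paths, with $x$ in even degree. Thus $[y,x]\simeq[x,y][1]$. For $A\subset S$, let $\cC(A)$ be the dg category of chords with endpoints in $A$. It depends only on the cyclic order of $A$, and $\Gamma$ acts strictly on $\cC(S)$.

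If $x\le x'$ and $y\le y'$ in $\R$, the pair of paths $x\to x'$, $y\to y'$ is a closed even morphism $e:[x,y]\to[x',y']$. These morphisms compose strictly. For a set $K$ of chords, let $\partial K$ be the set of their endpoints. We call $K$ \emph{connected} if any two of its members are joined by a chain of crossing chords in $K$.

The next lemma is essentially contained in \cite{DK}. We include a proof valid over any ring.

\begin{lemma}\label{basic}
\begin{enumerate}
\item The group $H^0\hom([x,y],[x',y'])$ is $R\cdot e$ if there are lifts with $x\le x'<y\le y'<x+1$, and is zero otherwise. The morphism $e$ is null-homotopic if $x'\ge y$ or $y'\geq x+1$.
\item For $s<s'\le t<t'<s+1$ there is an exact triangle
\[
[s,t]\to[s,t']\oplus[s',t]\to[s',t'],
\]
where $[t,t]$ is understood to be contractible. In particular $[x,y]\to[x,z]\to[y,z]$ is exact for $x<y<z<x+1$. If $[x,y]\prec[x',y']$, the fiber of $e$ is $[x,x']\oplus[y',y]$.
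\item If $A=\{a_1<\dots<a_n\}$, the chords $[a_1,a_{j+1}]$, $1\le j<n$, give a Morita equivalence $\sA_{n-1}\simeq\cC(A)$. For $p<q$, the chord $[a_p,a_q]$ corresponds to the interval module which is $R$ at the vertices $p\le j<q$.
\item A connected set $K$ split-generates $\cC(\partial K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Composition of paths is cancellative. So the even cocycles have a basis of morphisms $e$, one for each lift of $[x',y']$ with $x\le x'$ and $y\le y'$. The coboundaries are spanned by those for which there is a path $y\to x'$ or $x+1\to y'$. This proves (1).

The sequence in (2), with one sign inserted, is split exact on the underlying objects of the factorizations; here $[t,t]$ is the factorization $(1,w)$. Applying it to $[y'-1,x']$ and $[x,y]$ gives the last assertion of (2). The connecting morphism is a generator because, by (1), $[x,y]$ has no morphisms to either summand.

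Part (3) follows from (1) and (2). For (4), declare $x\sim y$ if $x=y$ or $[x,y]$ lies in the thick subcategory generated by $K$. By (2) this is an equivalence relation, and the four endpoints of two crossing members of $K$ are equivalent.
\end{proof}

\begin{lemma}\label{glue}
Let $A=A_1\cup A_2$ and $B=A_1\cap A_2$, with $|B|\ge2$. Suppose that any $a_1\in A_1\setminus B$ and $a_2\in A_2\setminus B$ are separated in $S$ by two points of $B$. Then
\[
\cC(A)\simeq\cC(A_1)\sqcup_{\cC(B)}\cC(A_2).
\]
\end{lemma}

\begin{proof}
The finite subsets of $A$ satisfying the same hypotheses are cofinal, so we may assume $A$ finite. If $A$ is a polygon cut into two along a diagonal, apply Lemma \ref{basic}(3) with one end of the diagonal as first point. The statement becomes the gluing of two linear quivers at a vertex. In general, the points of $A$ in any one component of $S\setminus B$ all lie in the same $A_i$. By the first case, $\cC(A)$ is obtained from $\cC(B)$ by attaching one polygon along a side of $B$ for each such component. The categories $\cC(A_1)$ and $\cC(A_2)$ are obtained by attaching complementary sets of these polygons.
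\end{proof}

\subsection{Continuous modules}
Write $\cM(A)=\Mod\cC(A)$, and $X(x,y)$ for the value of a module $X$ on $[x,y]$. If $A$ accumulates at $y\in A$ from above, put
\[
j_y(X)=\varinjlim_{z\downarrow y,\ z\in A}X(y,z).
\]
We say that $X$ is \emph{continuous at} $y$ if $j_y(X)=0$. By Lemma \ref{basic}(2), this means that
\begin{equation}\label{cont}
\varinjlim_{z\downarrow y}X(x,z)\simeq X(x,y)\quad\text{for all }x\ne y.
\end{equation}
The functor $j_y$ preserves colimits, and it can be computed on any subset of $A$ that contains $y$ and accumulates at $y$ from above. It vanishes on $h_{[a,b]}$ unless $y\in\{a,b\}$.

\begin{definition}
The category $\cP(A)\subset\cM(A)$ consists of the modules that are continuous at every point of $A$ at which $A$ accumulates from above.
\end{definition}

\begin{lemma}\label{extend}
Let $B\subset A$, and suppose that $B$ accumulates from above at each point of $A\setminus B$. Then restriction identifies the modules in $\cM(A)$ that are continuous at all points of $A\setminus B$ with $\cM(B)$. In particular $\cP(S)\simeq\cP(B)$ for every dense $B\subset S$.
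\end{lemma}

\begin{proof}
Induction $\cM(B)\to\cM(A)$ is fully faithful. Its image consists of modules continuous at $A\setminus B$, since this holds for representables. If $X$ is continuous at $A\setminus B$, so is the cone of the counit map to $X$. That cone vanishes on $\cC(B)$, hence everywhere by \eqref{cont}.
\end{proof}

\subsection{The module of a closed geodesic}
For a chord $m$, define
\[
h^-_m=\varinjlim_{v\prec m}h_v\ \in\cM(S).
\]
The colimit is filtered. It can be computed along any sequence $m_1\prec m_2\prec\cdots$ of chords $m_n\prec m$ converging to $m$. A given point is an endpoint of at most one $m_n$, so $h_m^-\in\cP(S)$. Its endomorphisms are $\varprojlim_n h_m^-(m_n)\simeq R$.

Now let $m=[a,b]$ be an axis. Let $\gamma$ be the generator of its stabilizer with attracting point $b$, lifted to $\R$ so as to fix $a$ and $b$; reversing $m$ only shifts $h^-_m$. The module $h_m^-$ is naturally $\langle\gamma\rangle$-equivariant. Multiply this structure by $\varepsilon=\pm1$ and induce to $\Gamma$. We obtain an object $Z_m^\varepsilon\in\cP(S)^\Gamma$.

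\begin{lemma}\label{zigzag}
Let $v=[s,t]\prec m$ and $v'=[s,\gamma^{-1}t]$. As an equivariant module, $h_m^-$ is the cone of a map $\bigoplus_jh_{\gamma^jv'}\to\bigoplus_jh_{\gamma^jv}$. For $X\in\cM(S)^\Gamma$,
\[
\hom(Z^\varepsilon_m,X)\simeq\fib\big(X(v)\to X(v')\big),\qquad\xi\mapsto\xi|_{v'}-\varepsilon\,(\gamma^{-1}\xi)|_{v'}.
\]
In particular $Z_m^\varepsilon$ is compact.
\end{lemma}

\begin{proof}
The morphisms $e$ form a $\gamma$-invariant zigzag
\[
\cdots\to\gamma^{-1}v\leftarrow v'\to v\leftarrow\gamma v'\to\gamma v\leftarrow\cdots
\]
of chords $\prec m$. By Lemma \ref{basic}(2) and induction, the colimit of the part between $\gamma^{-n}v$ and $\gamma^nv$ is $[\gamma^{-n}s,\gamma^nt]$. These chords increase to $m$, so the colimit of the whole zigzag is $h_m^-$. This is the first assertion, and the formula follows by adjunction.
\end{proof}

\section{Laminations and sheaves of categories}

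\subsection{Construction of the sheaf}
Fix a geodesic lamination $\lambda$. For a convex open set $U\subset\bH$, let
\[
A(U)=\bigcup_{\sigma\cap U\neq\varnothing}\partial\sigma\ \subset S,
\]
where $\sigma$ runs over the strata.

\begin{proposition}\label{sheaf}
The assignment $U\mapsto\cM(A(U))$ is a sheaf on the convex open subsets of $\bH$.
\end{proposition}

\begin{proof}
The functor $U\mapsto\cC(A(U))$ preserves increasing unions. We claim that it also takes a union $U=U_1\cup U_2$, with all three sets convex, to a pushout. We may assume that both $U_i$ are nonempty. Put $B=A(U_1\cap U_2)$, and let $a_i\in A(U_i)\setminus B$. Choose strata $\sigma_i$ with $a_i\in\partial\sigma_i$, and points $p_i\in\sigma_i\cap U_i$. The segment from $p_1$ to $p_2$ contains a point of $U_1\cap U_2$. The stratum $\sigma$ through that point has $\partial\sigma\subset B$, so it differs from $\sigma_1$ and $\sigma_2$. The segment crosses a leaf $\ell$ which is $\sigma$ itself or a boundary leaf of $\sigma$, and $\sigma_1,\sigma_2$ lie in opposite closed half-planes bounded by $\ell$. Since $a_i\notin B$, the endpoints of $\ell$ strictly separate $a_1$ from $a_2$. In particular $a_1\neq a_2$, so $A(U_1)\cap A(U_2)=B$. The claim follows from Lemma \ref{glue}.

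Now let $\mathcal R$ be a covering sieve of a convex open set $U$. For convex open $V\subset U$ consider
\begin{equation}\label{descent}
\cM(A(V))\longrightarrow\varprojlim_{W\in\mathcal R}\cM(A(W\cap V)).
\end{equation}
Both sides take increasing unions and convex binary unions to limits. The map is an equivalence for $V\in\mathcal R$, because $W\mapsto W\cap V$ is right adjoint to the inclusion of $\{W\in\mathcal R:W\subset V\}$ and hence is cofinal. Suppose $V$ is relatively compact in $U$. In the Klein model, cut $V$ by overlapping vertical and horizontal strips whose width is small compared with a Lebesgue number of $\mathcal R$. Induction on the number of strips shows that \eqref{descent} is an equivalence for $V$. An increasing union then gives the case $V=U$.
\end{proof}

\begin{definition}
A point $y\in S$ is \emph{active at} $p\in\bH$ if, for every convex open neighborhood $V$ of $p$, the set $A(V)$ contains $y$ and accumulates at $y$ from above. We let $\widetilde\cF_\lambda(U)\subset\cM(A(U))$ be the full subcategory of modules continuous at every $y$ that is active at some point of $U$.
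\end{definition}

Each of these conditions can be tested in any neighborhood of the point $p$, so $\widetilde\cF_\lambda$ is a subsheaf. Convex open sets form a basis closed under finite intersections, so it extends uniquely to a $\Gamma$-equivariant sheaf on $\bH$. We define $\cF_\lambda$ to be its descent to $\Sigma$. Thus $\cF_\lambda(\Sigma)=\widetilde\cF_\lambda(\bH)^\Gamma$.

\subsection{Global sections}

\begin{lemma}\label{active}
A point $y\in A(\bH)$ is nowhere active if and only if there are leaves $[y,z]$ and $[y,y']$ with $y<z<y'<y+1$, the second of which lifts a closed leaf.
\end{lemma}

\begin{proof}
Let $T$ be the set of $z\in(y,y+1)$ such that $[y,z]$ is a leaf. It is closed in this interval, so there are three cases.

Suppose $T$ is empty. Then $y\in\partial\sigma$ for a gap $\sigma$, and $\partial\sigma$ accumulates at $y$ from above, since otherwise a boundary leaf would end at $y$. So $y$ is active at every point of $\sigma$.

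Suppose $T$ has a least element $z$, and let $p$ lie on $\ell=[y,z]$. On the side facing the arc $(y,z)$, the leaf $\ell$ either bounds a gap $\sigma$ or is a limit of leaves $[y_n,z_n]$. In the first case $\partial\sigma$ accumulates at $y$ from above, by minimality of $z$. In the second case $y_n>y$, again by minimality, and $y_n\to y$. Either way $y$ is active at $p$.

Finally suppose that there are $z_n\in T$ strictly decreasing to $y$. A bounded set $V$ misses the half-plane cut off by $[y,z_n]$ for large $n$, and then $A(V)$ misses the arc $(y,z_n)$. So $y$ is nowhere active.

It remains to identify the third case. The open ideal triangle with vertices $y,z_{n+1},z_n$ meets a gap $\sigma_n$, since $\tilde\lambda$ has empty interior. We have $\partial\sigma_n\subset\{y\}\cup\overline{(z_{n+1},z_n)}$, and $\sigma_n$ is not contained in the convex hull of that arc. So $\sigma_n$ has a spike at $y$. Two of these spikes lie in the same $\Gamma$-orbit, whence $y$ is an endpoint of an axis $[y,y']$. For large $n$ we have $z_n<y'$. The translates of $[y,z_n]$ by the stabilizer of the axis accumulate on the axis, which is therefore a leaf. Conversely, given $[y,z]$ and $[y,y']$ as in the statement, the translates of $z$ by that stabilizer accumulate at $y$ from above.
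\end{proof}

\begin{proposition}\label{global}
Restriction gives a fully faithful functor $\cP(S)^\Gamma\to\cF_\lambda(\Sigma)$. Its image consists of the objects $X$ with $j_y(X)=0$ at all the points $y$ described in Lemma \ref{active}. It is an equivalence if and only if no leaf spirals negatively.
\end{proposition}

\begin{proof}
The set $A=A(\bH)$ is dense, so $\cP(S)\simeq\cP(A)$ by Lemma \ref{extend}. The category $\cP(A)$ is cut out of $\widetilde\cF_\lambda(\bH)$ by continuity at the nowhere active points. It remains to show that this is a nontrivial condition if such a point $y$ exists. Choose a strictly increasing sequence $z_n\in A\cap(y,y+1)$ and let $X_0=\varinjlim h_{[y,z_n]}$. Then $j_y(X_0)\simeq R$, and $j_x(X_0)=0$ for $x\ne y$. The equivariant module $\bigoplus_{\gamma\in\Gamma}\gamma X_0$ is continuous exactly away from the orbit of $y$. It lies in $\cF_\lambda(\Sigma)$ but not in $\cP(A)^\Gamma$.
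\end{proof}

\subsection{The topological Fukaya category of a complementary region}
Let $\lambda\ne\varnothing$ and let $N$ be a component of $\Sigma\setminus\lambda$. It determines a marked surface: each closed boundary geodesic is collapsed to an interior marked point, and each spike becomes a marked point on the boundary. Choose an ideal triangulation of this marked surface. Following \cite{DK}, $\cW(N)$ is the split closure of the colimit, over the dual graph, of a copy of $\cC(\text{3 points})$ for each triangle and of $\cC(\text{2 points})$ for each interior edge. It models the partially wrapped Fukaya category \cite{HKK}.

Let $\sigma$ be a gap over $N$, with stabilizer $\Gamma_\sigma$. Let $B_\sigma$ be the set of initial points $x$ of the components $(x,y)$ of $S\setminus\partial\sigma$.

\begin{proposition}\label{region}
The sheaf $\cF_\lambda$ is locally constant on $N$, and
\[
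\cF_\lambda(N)\simeq\cP(\partial\sigma)^{\Gamma_\sigma}\simeq\cM(B_\sigma)^{\Gamma_\sigma}\simeq\Mod\cW(N).
\]
\end{proposition}

\begin{proof}
For nonempty convex $V\subset\sigma$ we have $A(V)=\partial\sigma$ and $\widetilde\cF_\lambda(V)=\cP(\partial\sigma)$. This gives local constancy and the first equivalence. The set $\partial\sigma$ is nowhere dense. It fails to accumulate from above exactly at the points of $B_\sigma$, and $B_\sigma$ accumulates from above at all its other points. So Lemma \ref{extend} gives the second equivalence.

The cyclically ordered $\Gamma_\sigma$-set $B_\sigma$ indexes the boundary leaves of $\sigma$. It is therefore the set of vertices of the lifted triangulation. By Lemma \ref{glue}, $\cM(B_\sigma)$ is the limit of the categories of triangles and edges over the dual tree. The group $\Gamma_\sigma$ acts freely on this tree, and taking fixed points gives the limit over the dual graph.
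\end{proof}

\section{Covering spaces and equivariance}

In this section we prove Theorem \ref{circle}. Both sides are obtained from the case of $\Z$ by passing to $R$-modules, so \emph{we take $R=\Z$ throughout}.

\subsection{The lifted category}
The objects of $\tA$ are the lifts to $\bH$ of the objects of $\cA$. For two such axes, let $\tA(\ell,m)$ be the direct \emph{product}, and $\tAf(\ell,m)$ the direct \emph{sum}, of one copy of $\Z$ for each lifted Floer generator from $\ell$ to $m$. They coincide unless $\ell$ and $m$ are the same line. Operations count lifts of the rigid solutions on $\Sigma$.

For given boundary axes, only finitely many lifted solutions have a prescribed corner, by the finiteness recalled in Section \ref{fukaya}. Hence $\tA$ is an $A_\infty$-category with a strict action of $\Gamma$, and an operation with one input in $\tAf$ has output in $\tAf$.

We use three standard facts about Floer theory on surfaces; see \cite[Sections 2--4]{Ab}, \cite[Section 13b]{Se1} and \cite[Sections 6--7]{Se2}. They are usually stated on $\Sigma$. The continuation maps in their proofs count finitely many solutions, so they lift just as the operations do.
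\begin{enumerate}
\item[(F1)] The category $\tA$ is cohomologically unital. Reversing orientation acts as the shift, and the two spin structures give isomorphic objects. The complexes $\tA(m,m)$ and $\tAf(m,m)$ compute $H^*(m)=\Z$ and $H^*_c(m)=\Z[-1]$. For distinct lines, $H^*\tA(\ell,m)$ is $\Z$ if they cross and zero otherwise.
\item[(F2)] For pairwise distinct lines, products and Massey products are computed, after a small perturbation removing triple points, by counting convex polygons whose sides occur counterclockwise. A triangle with even corners counts $+1$ when the spin structures are trivial, that is, carry no marked point.
\item[(F3)] If $\ell$ crosses $m$, the product $H^*\tAf(\ell,m)\otimes H^*\tA(m,\ell)\to H^*\tAf(m,m)$ is an isomorphism. This is Poincar\'e duality.
\end{enumerate}
If $\ell\prec m$, the crossing point is an even generator $e_{\ell m}$. By (F2),
\begin{equation}\label{product}
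e_{mn}\,e_{\ell m}=\pm e_{\ell n}\quad\text{whenever }\ell\prec m\prec n\text{ and }\ell\prec n,
\end{equation}
and the sign is $+$ for trivial spin structures.

\subsection{Axes and chords}

\begin{proposition}\label{compare}
There is a $\Gamma$-equivariant equivalence $\Perf\tA\simeq\Perf\cC(D)$ taking each axis to the chord with the same endpoints.
\end{proposition}

\begin{proof}
By (F1) we may keep only the trivial spin structures. For a set $K$ of axes, closed under reversal, let $E_K$ be the space of fully faithful functors from the full subcategory $\tA_K$ to $\Perf\cC(D)$ that take each axis to the corresponding chord, up to isomorphism. Write $E$ when $K$ is the set of all axes. By Lemma \ref{basic}(4), every point of $E$ is a Morita equivalence. The group $\Gamma$ acts on $E$, and we need a homotopy fixed point.

\smallskip
\emph{Step 1: $E_K$ is nonempty for finite $K$.} Write $\partial K=\{a_1<\dots<a_n\}$. By density there are axes $T_j=[s_j,t_j]$, for $1\le j<n$, with
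\[
a_n-1<s_1<\dots<s_{n-1}<a_1,\qquad a_j<t_j<a_{j+1}.
\]
Cocycles representing the generators $T_j\to T_{j+1}$ define a functor $\sA_{n-1}\to\tA$. Restricting representable modules gives $\Phi:\tA_K\to\Mod\sA_{n-1}$. By (F1) and \eqref{product}, for $p<q$ the module $\Phi[a_p,a_q]$ is the interval module on $p\le j<q$. By Lemma \ref{basic}(3) we may regard $\Phi$ as a functor to $\Perf\cC(\partial K)$ taking each axis to its chord.

Corresponding morphism groups are both zero or both $\Z$, so it suffices to see that $\Phi$ preserves generators. This is clear for units. Let $\ell=[a_p,a_q]$ and $m=[a_r,a_s]$ with $p<r<q<s$. The even generator $\ell\to m$ acts by $\pm1$ at the vertex $r$, by \eqref{product}. For the odd generator $f:m\to\ell$, put $i=r-1$ and $j=s-1$. Then $T_i$ misses $m$ and $T_j$ misses $\ell$, so the Massey product of the generators
\[
T_i\to T_j\to m\xrightarrow{f}\ell
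\]
is defined without indeterminacy. The endpoints occur in the order
\[
s_i<s_j<a_p<t_i<a_r<a_q<t_j<a_s.
\]
Hence the four lines bound exactly one convex quadrilateral, whose sides are $T_i,T_j,m,\ell$ in counterclockwise order. The Massey product is therefore $\pm1$. It is the value at $\Phi(f)$ of a linear functional on $H^1\hom(\Phi m,\Phi\ell)\cong\Z$, namely the same bracket formed in $\sA_{n-1}$-modules. So $\Phi(f)$ is a generator.

\smallskip
\emph{Step 2: $E$ is nonempty and connected, with $\pi_1E=\{\pm1\}$.} Choose an exhaustion $K_1\subset K_2\subset\cdots$ of the axes by finite connected sets with the following property. For each pair $[x,y]\prec[x',y']$ in $K_n$, the set $K_{n+1}$ contains an axis crossing $[x,x']$ but not $[y,y']$.

We claim that a fully faithful functor $\Psi:\Perf\cC(\partial K_{n+1})\to\Perf\cC(D)$ which fixes the chords of $K_{n+1}$ up to isomorphism is isomorphic to the inclusion on $\cC(\partial K_n)$. For a crossing pair in $K_n$, the functor fixes the fiber $[x,x']\oplus[y',y]$ of the generator. This object has endomorphism ring $\Z\times\Z$, so $\Psi$ fixes or exchanges the two summands. The extra axis excludes an exchange. If $\Psi$ fixes two sides of an ideal triangle it fixes the third, which is the cone of a generator. By connectedness, $\Psi$ fixes every chord of $\partial K_n$. It preserves the arrows of the quiver in Lemma \ref{basic}(3) up to sign, and the claim follows.

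By the claim, all points of $E_{K_{n+1}}$ restrict into a single component of $E_{K_n}$. These components are compatible, so $E=\varprojlim E_{K_n}$ is nonempty. After choosing one of its points, the claim identifies $E$ with the limit over $n$ of the component of the inclusion in the space of functors $\cC(\partial K_n)\to\Perf\cC(D)$. In the quiver of Lemma \ref{basic}(3), composition with an arrow identifies the endomorphisms of either end with the morphisms between them. So each of these components is $BGL_1(\Z[u^{\pm1}])$, and the transition maps are equivalences. This proves the assertion.

\smallskip
\emph{Step 3: equivariance.} Since $B\Gamma=\Sigma$ is two-dimensional, it suffices to find a homotopy fixed point in the fundamental groupoid of $E$. Let $G$ be the annulus of all chords. For $\Phi\in E$ and an axis $\ell$, let $L_\Phi(\ell)$ be the two-element set of isomorphisms, in the homotopy category, from $\Phi(\ell)$ to the chord $\ell$. If $\ell\prec m$, there is a bijection $L_\Phi(\ell)\to L_\Phi(m)$ defined by requiring that $\Phi(e_{\ell m})$ correspond to $e$. These bijections are transitive on triples as in \eqref{product}, because the sign there is $+$. In a small coordinate box of $G$, any two axes have a common upper bound for $\prec$. The bijections therefore identify all the sets $L_\Phi(\ell)$ in the box, and define a double cover $L_\Phi$ of $G$.

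The construction commutes with $\Gamma$, and $-1\in\pi_1E$ acts by the deck transformation. So the fundamental groupoid of $E$ is equivariantly equivalent to the groupoid of double covers of $G$ isomorphic to $L_\Phi$. It remains to see that both double covers of $G$ admit an equivariant structure. This is clear for the trivial one. The connected one is the quotient of $SL_2(\R)$ by the positive diagonal matrices, and $\Gamma$ lifts to $SL_2(\R)$ because $\chi(\Sigma)$ is even.
\end{proof}

From now on we identify $\Mod\tA$ with $\cM(D)$, and $\cP(D)$ with $\cP(S)$.

\subsection{Equivariant branes}
For an axis $m$ let $Y(m)=\tAf(-,m)$. For an object $c$ of $\cA$ let
\[
Y(c)=\bigoplus_{m\text{ over }c}Y(m),
\]
a strictly equivariant module. Taking the sum of all lifts of a generator identifies
\begin{equation}\label{invariants}
\cA(c,c')=\Big(\prod_{m,m'}\tA(m,m')\Big)^\Gamma ,
\end{equation}
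where $m$ and $m'$ run over the lifts of $c$ and $c'$. The formulas of the Yoneda embedding involve only finite sums when applied to an element of $Y(c)$. They make $Y$ an $A_\infty$-functor $\cA\to\cM(D)^\Gamma$.

\begin{lemma}\label{image}
There is an isomorphism $Y(m)\simeq h_m^-$. Consequently $Y(c)\simeq Z_m^\varepsilon$, up to shift, for a lift $m$ of $c$ and some sign $\varepsilon$.
\end{lemma}

\begin{proof}
Choose axes $m_1\prec m_2\prec\cdots\prec m$ converging to $m$. By \eqref{product}, the generators of $H^0Y(m)(m_n)$ can be chosen compatibly, and they give a map $h_m^-=\varinjlim h_{m_n}\to Y(m)$. Evaluate it on an axis $\ell$. If $\ell$ and $m$ are disjoint, then so are $\ell$ and $m_n$ for large $n$, and both sides vanish. If they cross, orient $\ell$ so that $\ell\prec m$. Then $\ell\prec m_n$ for large $n$, and the map is an isomorphism by \eqref{product}. For $\ell=m$ use (F3).

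The module $Y(c)$ is induced from the infinite cyclic stabilizer of $m$. The automorphisms of $h^-_m$ are $\pm1$, so an equivariant structure for this group differs from the natural one by a sign.
\end{proof}

\begin{proposition}\label{faithful}
The functor $Y:\cA\to\cP(S)^\Gamma$ is fully faithful.
\end{proposition}

\begin{proof}
The product in \eqref{invariants} is a complex of coinduced modules, since $\Gamma$ permutes the lifted generators freely. As $B\Gamma$ is a finite complex, its invariants agree with its homotopy invariants. It is thus enough to show, for each $m$, that the first of the maps
\[
\prod_{m'}\tA(m,m')\longrightarrow\hom\Big(Y(m),\bigoplus_{m'}Y(m')\Big)\longrightarrow\prod_{m'}\hom(Y(m),Y(m'))
\]
is a quasi-isomorphism. With $m_n$ as above, $\hom(Y(m),X)=\varprojlim X(m_n)$.

For fixed $m'$, the tower $V_n^{m'}=H^*\tAf(m_n,m')$ is eventually constant. The map from $H^*\tA(m,m')$ to its limit is an isomorphism: this follows from \eqref{product} if the lines are distinct, and from unitality if they coincide. So the composite is a quasi-isomorphism.

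The transition map $V^{m'}_{n+1}\to V_n^{m'}$ vanishes unless $m'$ meets both $m_n$ and $m_{n+1}$. The geodesics meeting two given crossing geodesics all pass through one compact set, so only finitely many lifts $m'$ of $c'$ do this. Hence the transition maps of the tower $\prod_{m'}V_n^{m'}$ factor through $\bigoplus_{m'}V_n^{m'}$. The two towers have the same $\varprojlim$ and $\varprojlim^1$, and the second map is a quasi-isomorphism as well.
\end{proof}

\subsection{Essential surjectivity}

\begin{proposition}\label{generation}
Fix a spin structure on each nonseparating simple closed geodesic. If $X\in\cP(S)^\Gamma$ satisfies $\hom(Y(c),X)=0$ for all of these branes $c$, then $X=0$.
\end{proposition}

\begin{proof}
Let $\ell=[x,y]$ lift a nonseparating simple closed geodesic $c_0$, and let $\ell\prec\ell'=[x',y']$. We show that $X(\ell')\to X(\ell)$ is zero on cohomology.

We first find $\gamma\in\Gamma$, representing a nonseparating simple closed curve, such that
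\begin{equation}\label{pingpong}
\gamma\,\overline{(x',x+1)}\subset(y,y').
\end{equation}
Let $\eta$ generate the stabilizer of $\ell$, with attracting point $y$. Let $\delta$ represent a simple loop, based on $c_0$, that meets $c_0$ once transversely. A lift of this loop crosses $\ell$ and $\delta\ell$ with the same coorientation. After possibly inverting $\delta$, it follows that $\delta$ maps $\overline{(y,x+1)}$ into $(y,x+1)$. The arcs $\eta^n\overline{(x',x+1)}$ shrink to $\overline{(y,x+1)}$. For large $n$ their images under $\delta$ lie in a fixed compact subset of $(y,x+1)$, which $\eta^n$ carries into $(y,y')$. So $\gamma=\eta^n\delta\eta^n$ satisfies \eqref{pingpong} for large $n$. It is conjugate to $\delta\eta^{2n}$, which is the image of $\delta$ under a power of the Dehn twist about $c_0$, and is thus simple and nonseparating.

By \eqref{pingpong}, the axis $m$ of $\gamma$ satisfies $\ell\prec m\prec\ell'$. By hypothesis and Lemma \ref{image}, $\hom(Z_m^\varepsilon,X)=0$ for some $\varepsilon$. Let $\xi\in H^*X(\ell')$, and for $v\prec m$ put
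\[
\zeta_v=\sum_{j\in\Z}\varepsilon^j(\gamma^j\xi)|_v\ \in H^*X(v),
\]
where we restrict along $e:v\to\gamma^j\ell'$. This morphism is null-homotopic for large $|j|$ by Lemma \ref{basic}(1), so the sum is finite. The classes $\zeta_v$ are compatible with restriction, and $\gamma^{-1}\zeta_v=\varepsilon\zeta_{\gamma^{-1}v}$. Thus $\zeta_v$ is killed by the map of Lemma \ref{zigzag}. That map is a quasi-isomorphism, so $\zeta_v=0$.

Take $v=\ell$. By \eqref{pingpong} we have $\gamma^jx'>y$ for $j\ge1$, and $\gamma^jy'>x+1$ for $j\le-1$. So only the term $j=0$ survives, and $\xi|_\ell=0$ as claimed.

By continuity $X(\ell)=\varinjlim_{\ell'\downarrow\ell}X(\ell')$, and hence $X(\ell)=0$. Now choose a filling system of nonseparating simple closed geodesics. Their lifts form a connected set $K$, so $X$ vanishes on $\cC(\partial K)$ by Lemma \ref{basic}(4). Since $\partial K$ is dense, $X=0$.
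\end{proof}

\begin{proof}[Proof of Theorems \ref{circle} and \ref{main}]
The objects $Y(c)$ are compact by Lemmas \ref{zigzag} and \ref{image}, and they generate by Proposition \ref{generation}. So the fully faithful functor $Y$ extends to an equivalence $\Mod\cA\simeq\cP(S)^\Gamma$. This proves Theorem \ref{circle}. Theorem \ref{main} now follows from Propositions \ref{global} and \ref{region}.
\end{proof}

\section{Pants decompositions}

We return to an arbitrary ring $R$ and specialize to laminations with finitely many leaves.

\begin{proof}[Proof of Theorem \ref{multicurve}]
Consider the tree whose vertices are the gaps $\sigma$ and whose edges are the leaves $\ell$ of $\tilde\lambda$. By Lemma \ref{glue}, $\cM(A(\bH))$ is the limit over this tree of the categories $\cM(\partial\sigma)$ and $\cM(\partial\ell)$. Every point of $A(\bH)$ is active at the points of some gap, so $\cP(S)$ is the limit of the categories $\cP(\partial\sigma)$ and $\cM(\partial\ell)$. We take $\Gamma$-fixed points. Leaves have infinite cyclic stabilizers, so Theorem \ref{circle} and Proposition \ref{region} give
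\begin{equation}\label{big}
\Fuk_\infty(\Sigma)\simeq\varprojlim\Big(\prod_N\Mod\cW(N)\rightrightarrows\prod_c\Mod R[t^{\pm1}]\Big).
\end{equation}

The arrows are explicit. Let $(x,y)$ be a component of $S\setminus\partial\sigma$, let $\gamma$ generate its stabilizer with attracting point $y$, and let $z\in B_\sigma\setminus\{x\}$. By \eqref{cont},
\[
X(x,y)=\varinjlim_nX(x,\gamma^nz).
\]
So restriction to the cylinder inverts the operation of wrapping an arc once around the puncture. For a pair of pants this is the localization at one of the three coordinates used in \cite{PS2}. It takes an arc to a sum of shifted free $R[t^{\pm1}]$-modules of rank one, one for each end of the arc at that puncture. In particular it preserves compact objects.

As the limit \eqref{big} is finite, an object with compact components is compact. For the converse it suffices to show that each generator $Y(c)$ restricts to a compact object of $\cM(B_\sigma)^{\Gamma_\sigma}$. If $s,t\notin\partial\sigma$, then by Lemma \ref{basic}(1) the restriction of $h_{[s,t]}$ to $B_\sigma$ is representable or zero. It is represented by the chord joining the initial points of the components of $S\setminus\partial\sigma$ containing $s$ and $t$, and it is zero if these components agree.

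The restriction of $Y(c)$ is a sum over the $\Gamma_\sigma$-orbits of lifts $m$ of $c$, and only finitely many orbits meet $\overline\sigma$. Suppose $m\not\subset\overline\sigma$. Then the endpoints of $m$ are not in $\partial\sigma$. Indeed, either $m$ crosses leaves accumulating at both of its ends, or it lies in the closure of another gap and shares no endpoint with a boundary leaf of $\sigma$. So $h_m^-$ restricts to a representable module if $m$ crosses $\sigma$, and to zero otherwise. Its stabilizer in $\Gamma_\sigma$ is trivial, so its orbit contributes a compact summand.

If $m\subset\overline\sigma$, its stabilizer lies in $\Gamma_\sigma$. Apply Lemma \ref{zigzag} with the endpoints of $v$ outside $\partial\sigma$. This presents the contribution of the orbit as the cone of a map between two modules, each zero or induced from a representable. It is again compact. The theorem follows by taking compact objects in \eqref{big}.
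\end{proof}

\begin{proof}[Proof of Corollary \ref{discs}]
Take a geodesic pants decomposition, and cut each pair of pants into two ideal triangles by three leaves spiralling positively onto its boundary. Let $\lambda$ be the resulting lamination and $\cF=\cF_\lambda$. The descent statement follows from Theorem \ref{main}.

Let $U$ be a small disc centered at $p$. If $p$ lies in a triangle then $A(U)$ has three points, and if it lies on a spiralling leaf then $A(U)$ has four. Lemma \ref{basic}(3) gives $\Mod\sA_2$ and $\Mod\sA_3$ respectively.

Suppose that $p$ lies on a lift $[x,y]$ of a closed leaf. The other leaves meeting $U$ are $[x,z_n]$ on one side, with $z_n\downarrow y$, and $[z_n',y]$ on the other, with $z_n'\downarrow x$. Thus $A(U)=\{x,y\}\cup\{z_n\}\cup\{z'_n\}$, and the active points are $x$ and $y$. Cut along $[x,y]$ using Lemma \ref{glue}, and apply Lemmas \ref{extend} and \ref{basic}(3) on each side. An object of $\cF(U)$ is then a pair of sequences
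\[
X(x,z_0)\to X(x,z_1)\to\cdots,\qquad X(z'_0,y)\to X(z'_1,y)\to\cdots,
\]
together with an identification of their colimits, each of which is $X(x,y)$.
\end{proof}

\end{document}
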